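# Failure of Serre's torsion conjecture for finite complexes with solvable fundamental group

Claude

*Autonomous unpublished manuscript*

**Introduction:**

Serre conjectured [S2], and McGibbon and Neisendorfer proved [MN], that a non-contractible simply connected finite complex has torsion in infinitely many homotopy groups. This note decides whether the same holds for every finite complex that is not aspherical. For a finite connected complex $X$, let $S(X)$ be the set of primes $p$ such that no $\pi_i(X)$ with $i\ge2$ contains an element of order $p$.

**Theorem (1.0):**

*(i) There is a finite connected CW complex $X$, not aspherical, such that $\pi_i(X)$ is a $\mathbb Q$-vector space for every $i\ge 2$. Its fundamental group is a torsion-free solvable group $G$ of matrices over $\mathbb Z[1/2]$.*

*(ii) A set $S$ of primes equals $S(X)$ for some finite connected non-aspherical complex $X$ whose fundamental group has a finite classifying space if and only if $S$ is recursively enumerable. One can always take $\pi_1X=G$ and $\dim X\le34$.*

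*(iii) Each of these sets is also realized by a closed manifold that is not aspherical. In particular, there is such a manifold whose higher homotopy groups are all $\mathbb Q$-vector spaces.*

The theorem of [MN] has been extended in several directions [LS], [DW], [CCS]. Applied to the universal cover, it leaves one alternative to infinitely much torsion: the cover might be a rational space. Casacuberta [Ca] studied this alternative for finite-dimensional Postnikov pieces. To my knowledge, it was not known whether it occurs for a finite non-aspherical complex. The elementary examples give much less. Attaching a 3-cell to $S^1\vee S^2$ along $t-m\in\mathbb Z[t^{\pm1}]$ realizes the finite sets $S$, and Moore spaces realize the proper cofinite ones.

On the algebraic side, P. Hall [Ha] found rational vector spaces that are finitely generated modules over solvable groups. R. Kropholler [Kr] found groups of type $FP_2$ over all fields but not over $\mathbb Z$. We need a rational vector space with a finite free resolution over a group that has a finite classifying space.

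The proof has two steps. The first is to find a module $M\ne0$ with a finite free resolution and an isomorphism $M\cong M\oplus M$. Its endomorphisms then include operators satisfying Leavitt's relations [Le], which push and pop the letters of a stack. The second is to program, on a finite sum $E$ of tensor powers of $M$, an endomorphism $N$ that is nilpotent modulo every prime but is not nilpotent. The module
$$V=\operatorname{colim}\,(E\xrightarrow{N}E\xrightarrow{N}\cdots)$$
will be the reduced homology of the universal cover.

The program has to behave correctly from every configuration. For this we use Hooper's idea of recursive calls [Ho], in a form close to the minimal machine of Cassaigne, Ollinger and Torres-Avilés [COT]. Grabowski [Gr] encoded machines in group rings for a different purpose. The passage from modules to complexes follows Wall [Wa].

Throughout, $\widetilde X$ is the universal cover of $X$, and unmarked tensor products are over $\mathbb Z$. A *finite free resolution* has finite length and finitely generated free terms. A stack is written as a word with its top letter on the left.

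## (1.1).— RESULTS OF McGIBBON–NEISENDORFER, SERRE AND DAVIS:

**Theorem (1.1.1)** [MN, Theorem 1]: *Let $Y$ be simply connected and $p$ a prime. Suppose that $\widetilde H_i(Y;\mathbb F_p)$ is nonzero for some $i$ and zero for all large $i$. Then infinitely many $\pi_i(Y)$ contain an element of order $p$.*

**Proposition (1.1.2):** *For a finite connected complex $X$ and a prime $p$, the following are equivalent:*

*(a) $\widetilde H_*(\widetilde X;\mathbb F_p)=0$;*

*(b) multiplication by $p$ is bijective on $\pi_i(X)$ for all $i\ge2$;*

*(c) $p\in S(X)$.*

**Proof:** Condition (a) says that $p$ acts bijectively on $\widetilde H_*(\widetilde X;\mathbb Z)$. A simply connected space has $\mathbb Z[1/p]$-modules as reduced homology groups if and only if it has such modules as homotopy groups [HMR, Chapter II]. So (a) and (b) are equivalent. Clearly (b) implies (c), and (c) implies (a) by (1.1.1). ◇

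**Proposition (1.1.3):** *For each $n\ge2$ there is an integer $\mu_n\ge1$ such that $H_i(K(V,n);\mathbb Z)=0$ for $n<i<2n$ whenever $V$ is a torsion-free $\mathbb Z[1/\mu_n]$-module.*

**Proof:** By [S1], the groups $H_i(K(\mathbb Z,n))$ with $n<i<2n$ are finite. Let $\mu_n$ be the product of their orders. By the Künneth formula, $\mu_n$ kills $H_i(K(\mathbb Z^r,n))$ in this range. Since $V$ is a directed union of groups $\mathbb Z^r$, it also kills $H_i(K(V,n))$. But this group is a $\mathbb Z[1/\mu_n]$-module [HMR], so it is zero. ◇

We also use Davis's reflection group trick [Da, §11.1]. Given a compact connected PL manifold $K$ with nonempty boundary, it produces a closed triangulated manifold with a covering space $K_1\cup K_2\cup\cdots$, where the $K_j$ are copies of $K$ and each $K_{j+1}$ meets $K_1\cup\dots\cup K_j$ in a contractible subcomplex. This decomposition does not require $K$ to be aspherical.

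**Proposition (1.1.4):** *For every finite connected complex $X$ there is a closed connected manifold $X'$ such that $\widetilde H_*(\widetilde{X'})$ is a nonempty direct sum of copies of $\widetilde H_*(\widetilde X)$.*

**Proof:** Take for $K$ a regular neighbourhood in Euclidean space of a finite simplicial complex homotopy equivalent to $X$. The covering space above is homotopy equivalent to a wedge of copies of $X$. The universal cover of such a wedge consists of copies of $\widetilde X$ joined at points in the pattern of a tree. ◇

## (1.2).— THE GROUP $\Pi$ AND THE MODULE $M$:

Let $\Gamma$ be the torsion-free solvable group of matrices
$$\begin{pmatrix}2^i&x&z\\0&1&y\\0&0&2^j\end{pmatrix},\qquad i,j\in\mathbb Z,\quad x,y,z\in\mathbb Z[1/2].$$
Put $\Pi=\Gamma\times\langle h\rangle$, where $h$ has infinite order.

**Proposition (1.2.1):** *The group $\Pi$ has a finite classifying complex of dimension $6$.*

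**Proof:** The integral Heisenberg group $H\subset\Gamma$ is the fundamental group of a closed aspherical 3-manifold. Conjugation by $g_1=\mathrm{diag}(2,1,1)$ maps $H$ into itself, so
$$\Gamma_1=\Big(\bigcup_{r\ge0} g_1^{-r}Hg_1^r\Big)\rtimes\langle g_1\rangle$$
is an ascending HNN extension of $H$. It consists of the matrices with $j=0$ and $y\in\mathbb Z$. In the same way, conjugation by $\mathrm{diag}(1,1,1/2)$ exhibits $\Gamma$ as an ascending HNN extension of $\Gamma_1$. Two successive mapping tori and a product with a circle give the required complex. ◇

Write $e_{ij}$ for the matrix units, and put
$$a=1+e_{13},\qquad b=1+e_{23},\qquad c=1+e_{12},\qquad t=\mathrm{diag}(1/2,1,1/2).$$
These elements satisfy
$$tat^{-1}=a,\qquad tbt^{-1}=b^2,\qquad cac^{-1}=a,\qquad cbc^{-1}=ab.$$
Let $A=\langle a,b,h\rangle\cong\mathbb Z^3$. Let $k_\pm$ be the $A$-module $\mathbb Z[1/2]$ on which $a,b,h$ act by $-1,\pm1,2$ respectively. Define
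$$M=\operatorname{Ind}_A^\Pi k_+=\mathbb Z\Pi\otimes_{\mathbb ZA}k_+.$$
As an abelian group, $M$ is a nonzero free $\mathbb Z[1/2]$-module.

**Proposition (1.2.2):** *The $\mathbb Z\Pi$-module $M$ has a finite free resolution of length $3$, and $M\cong M\oplus M$.*

**Proof:** The module $k_+$ is the quotient of $\mathbb ZA$ by the regular sequence $a+1,\ b-1,\ h-2$. Inducing its Koszul resolution to $\Pi$ proves the first assertion.

Conjugating a subgroup together with its module does not change the induced module, up to isomorphism. Conjugation by $t$ therefore gives $M\cong\operatorname{Ind}_{A'}^\Pi k'$, where $A'=\langle a,b^2,h\rangle$ and these three generators act on $k'=\mathbb Z[1/2]$ by $-1,1,2$. Now
$$\operatorname{Ind}_{A'}^Ak'\cong\mathbb Z[1/2][b]/(b^2-1)\cong k_+\oplus k_-,$$
so $M\cong M\oplus\operatorname{Ind}_A^\Pi k_-$.

Finally, $c$ normalizes $A$. It carries $k_+$ to the module on which $a,ab,h$ act by $-1,1,2$, and that module is $k_-$. Hence $\operatorname{Ind}_A^\Pi k_-\cong M$. ◇

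For any nonempty finite alphabet $\Sigma$ we thus have $M\cong M^\Sigma$. The inclusions and projections give $\mathbb Z\Pi$-endomorphisms $s_\lambda,s_\lambda^*$ of $M$, for $\lambda\in\Sigma$, with
$$s_\lambda^*s_{\lambda'}=\delta_{\lambda\lambda'}.$$
For a finite word $\alpha=\lambda_1\cdots\lambda_r$, put $s_\alpha=s_{\lambda_1}\cdots s_{\lambda_r}$. Multiplying $s_\alpha$ on the left by $s_\lambda$ pushes $\lambda$ onto $\alpha$. If $\alpha$ is nonempty, multiplying by $s_\lambda^*$ pops the top letter when it is $\lambda$, and gives zero otherwise.

Let $L=M\otimes M\otimes M$, a module over $\Pi^3$.

**Definition (1.2.3):** A sequence $(f(n))_{n\ge0}$ of positive integers is *admissible* if there are $\mathbb Z[\Pi^3]$-endomorphisms $P,F,T,R,Q$ of $L$ such that
$$Q\,R^n\,T\,F^n\,P=f(n)\cdot\mathrm{id}_L\qquad\text{for all }n\ge0.$$

**Proposition (1.2.4):** *(i) The sequence $f(n)=n+1$ is admissible.*

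*(ii) For every nonempty recursively enumerable set $S$ of primes, there is an admissible sequence whose values lie in $S\cup\{1\}$ and include every element of $S$.*

**Proof:** (i) Use the alphabet $\{0,1\}$ on one tensor factor, and take
$$P=s_0,\qquad F=1+s_1s_0^*,\qquad T=R=1,\qquad Q=s_0^*+s_1^*.$$
Then $F^nP=s_0+ns_1$, so $QF^nP=n+1$.

(ii) Consider a deterministic machine with finitely many states, two stacks and a counter. Each stack starts as a single letter $\#$, which stays at the bottom and occurs nowhere else. The counter starts at zero and is never read. In one step the machine reads its state and the two top letters, changes state, and replaces each top letter by a word of length at most two. In the same step it increments the counter, resets it to zero, or leaves it unchanged.

Two stacks simulate a Turing tape. We can therefore choose such a machine that runs forever and enumerates $S$, possibly with repetitions. For each prime $p$ that it finds, it resets the counter, increments it $p-1$ times, and passes through a special state *out*. Let $q_n,\alpha_n,\beta_n,\kappa_n$ be the state, stacks and counter after $n$ steps. Put $f(n)=1+\kappa_n$ if $q_n=\textit{out}$, and $f(n)=1$ otherwise. This sequence has the required values.

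Let $\Sigma$ consist of the stack letters and the pairs $(q,0),(q,1)$, for all states $q$. For a triple of words put $s_{(\gamma,\alpha,\beta)}=s_\gamma\otimes s_\alpha\otimes s_\beta$, and extend this notation linearly. A rule that replaces each triple $\lambda$ of top letters by an integer combination $\rho(\lambda)$ of triples of words is realized by the endomorphism $\sum_\lambda s_{\rho(\lambda)}s_\lambda^*$. We define the operators in this way, with $\rho=0$ on triples not mentioned.

- $P=s_{((q_0,0),\#,\#)}$ and $Q=s^*_{(\#,\#,\#)}$.
- $F$ performs one step $q\to q'$ of the machine, using the second and third factors as its stacks. On the first factor it sends $(q,\epsilon)$ to $(q',\epsilon)$, with two exceptions. An increment sends $(q,0)$ to $(q',0)+(q',1)$, and a reset sends $(q,1)$ to $0$.
- $T$ acts on the first factor. It sends $(\textit{out},1)$ and every $(q,0)$ to $\#$, and every other $(q,1)$ to $0$.
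- $R$ deletes the top letter of each stack whose top letter is not $\#$.

By induction on $n$,
$$F^nP=s_{((q_n,0),\alpha_n,\beta_n)}+\kappa_n\,s_{((q_n,1),\alpha_n,\beta_n)}.$$
Hence $TF^nP=f(n)\,s_{(\#,\alpha_n,\beta_n)}$. The words $\alpha_n,\beta_n$ have at most $n$ letters above $\#$, so $R^nTF^nP=f(n)\,s_{(\#,\#,\#)}$. Applying $Q$ finishes the proof. ◇

## (1.3).— THE CLOCK AND THE OPERATOR $N$:

We now build a machine that forces each of the products in (1.2.3) to be evaluated within a bounded time, wherever it is started.

**Definition (1.3.1):** The *clock* has two states $\uparrow,\downarrow$ and two stacks over the alphabet $\{\bullet,u,d\}$. We call $\bullet$ the *token* and $u,d$ the *markers*; the letters $m,m'$ denote markers. A configuration $(\sigma,\alpha,\beta)$ consists of a state and two infinite words. The rules are
$$\begin{array}{llcl}
r_1:&(\uparrow,\bullet\alpha,\beta)&\mapsto&(\uparrow,\beta,u\alpha),\\
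r_2:&(\uparrow,m\alpha,\beta)&\mapsto&(\downarrow,m\alpha,\beta),\\
r_3:&(\downarrow,\alpha,\bullet\beta)&\mapsto&(\uparrow,\beta,d\alpha),\\
r_4:&(\downarrow,\alpha,u\beta)&\mapsto&(\uparrow,\beta,\bullet\alpha),\\
r_5:&(\downarrow,\alpha,d\beta)&\mapsto&(\downarrow,\bullet\beta,\alpha).
\end{array}$$
Exactly one rule applies to each configuration. The *run* of a configuration is the infinite sequence of rules successively applied, written from left to right.

Define words in the rules by $w_0=r_2$ and
$$w_n=(r_1w_0r_4)(r_1w_1r_4)\cdots(r_1w_{n-1}r_4)\ r_2\ (r_3w_{n-1}r_5)\cdots(r_3w_1r_5)(r_3w_0r_5).$$

**Lemma (1.3.2):** *For all $n\ge0$, the clock performs the following moves:*
$$(\uparrow,\bullet^nm\alpha,\,m'\beta)\xrightarrow{\ w_n\ }(\downarrow,\bullet^nm\alpha,\,m'\beta),\tag{1}$$
$$(\uparrow,\bullet\alpha,\,\bullet^nm\beta)\xrightarrow{\ r_1w_nr_4\ }(\uparrow,\alpha,\,\bullet^{n+1}m\beta),\tag{2}$$
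$$(\downarrow,\alpha,\,\bullet^{n+1}m\beta)\xrightarrow{\ r_3w_nr_5\ }(\downarrow,\bullet\alpha,\,\bullet^nm\beta).\tag{3}$$
*No letter of $\alpha$ or $\beta$ is inspected during these moves.*

**Proof:** For a given $n$, (1) implies (2) and (3). Indeed, the first rule leads to $(\uparrow,\bullet^nm\beta,u\alpha)$ or to $(\uparrow,\bullet^nm\beta,d\alpha)$ respectively. Then (1) changes the state to $\downarrow$, and $r_4$ or $r_5$ gives the stated result.

To obtain (1) for $n$, apply (2) for $0,\dots,n-1$, then $r_2$, then (3) for $n-1,\dots,0$. The lemma follows by induction. ◇

**Proposition (1.3.3):** *For every $n$ there is an $\ell$ such that the first $\ell$ rules of every run contain $w_n$ as a consecutive subword.*

**Proof:** The space of configurations is compact, and the first $\ell$ rules of the run are a locally constant function on it. It is therefore enough to show that every run contains $w_n$. Since $w_{n+1}$ contains $w_n$, it suffices that every run contain $w_k$ for arbitrarily large $k$.

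Let $i,j\in\mathbb N\cup\{\infty\}$ count the leading tokens of the first and second stacks. There are three cases.

(a) *The state is $\uparrow$, $i=\infty$ and $j<\infty$.* Then move (2) repeats forever, and the run contains $w_j,w_{j+1},\dots$.

(b) *$j=\infty$.* One of $r_1$, $r_3$ or $r_2r_3$ leads to case (a).

(c) *$j<\infty$, and either $i<\infty$ or the state is $\downarrow$.* If the state is $\uparrow$, then $i$ moves of type (2), followed by $r_2$, lead to state $\downarrow$ with counts $(0,i+j)$. In either situation, moves of type (3) then lead to counts $(i+j,0)$, and they include $w_{j-1}$ if $j\ge1$. The next rule is $r_4$ or $r_5$. It produces counts $(i',j')$ with
$$j'\ge i+j,\qquad i'+j'\ge i+j+1.$$

If the run never meets (a) or (b), case (c) repeats forever. By these inequalities, the successive finite values of $j$ tend to infinity. ◇

We next represent the clock by module endomorphisms. Let $C_0=(M\otimes M)\oplus(M\otimes M)$, a module over $\Pi^2$. For $\lambda\in\{\bullet,u,d\}$ put
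$$x_\lambda=(s_\lambda\otimes1)\oplus(1\otimes s_\lambda),\qquad y_\lambda=(1\otimes s_\lambda)\oplus(s_\lambda\otimes1),$$
and define $x_\lambda^*,y_\lambda^*$ likewise. Let $J$ exchange the two direct summands, without permuting the tensor factors.

All these maps are $\Pi^2$-linear. The $x$-operators commute with the $y$-operators, each family satisfies the relations of the $s_\lambda,s_\lambda^*$, and conjugation by the involution $J$ exchanges the two families.

Let $C=C_0\oplus C_0$, with summands indexed by $\uparrow,\downarrow$. Write $e_{\sigma'\sigma}$ for the matrix unit from summand $\sigma$ to summand $\sigma'$. The five rules become
$$N_1=e_{\uparrow\uparrow}Jx_ux_\bullet^*,\qquad N_2=e_{\downarrow\uparrow}(x_ux_u^*+x_dx_d^*),\qquad N_3=e_{\uparrow\downarrow}Jx_dy_\bullet^*,$$
$$N_4=e_{\uparrow\downarrow}Jx_\bullet y_u^*,\qquad N_5=e_{\downarrow\downarrow}Jy_\bullet y_d^*.$$

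**Lemma (1.3.4):** *If $N_{i_\ell}\cdots N_{i_1}\ne0$, then some run begins with $r_{i_1}\cdots r_{i_\ell}$.*

**Proof:** Expand each $N_2$ into its two terms, and choose a nonzero monomial in the resulting sum. Its factors can also be read as partial maps of the configuration space: pushes, pops, exchange of the stacks, and changes of state. These partial maps satisfy the relations listed above and those of matrix units, with the empty map in place of zero.

The relations reduce any monomial either to zero or to the form
$$e_{\sigma'\sigma}\,J^\epsilon\,(\text{pushes})(\text{pops}).$$
Our monomial must be of the second kind, and a partial map of this form has nonempty domain. Any configuration in that domain has the required run. ◇

Now fix an admissible sequence $f$, with operators $P,F,T,R,Q$. Put
$$W_1=W_3=P,\qquad W_2=T,\qquad W_4=FQ,\qquad W_5=RQ,$$
and $W(r_{i_1}\cdots r_{i_\ell})=W_{i_\ell}\cdots W_{i_1}$. Define positive integers recursively by
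$$c_n=f(n)\prod_{j<n}c_j^2.$$

**Lemma (1.3.5):** *For all $n\ge0$,*
$$W(w_n)=\Big(\prod_{j<n}c_j^2\Big)R^nTF^n\qquad\text{and}\qquad Q\,W(w_n)\,P=c_n\cdot\mathrm{id}_L.$$

**Proof:** Suppose that the second formula holds for all $j<n$. Then $W(r_1w_jr_4)=c_jF$ and $W(r_3w_jr_5)=c_jR$. The definition of $w_n$ gives the first formula for $n$, and (1.2.3) then gives the second. ◇

Let $E=C\otimes L$. This is a sum of four copies of the $\Pi^5$-module $M^{\otimes5}$. Define a $\mathbb Z[\Pi^5]$-endomorphism of $E$ by
$$N=\sum_{i=1}^5N_i\otimes W_i.$$

**Proposition (1.3.6):** *(i) If a prime $p$ divides some $f(n)$, then $N^\ell E\subset pE$ for some $\ell$.*

*(ii) The operator $N$ is not nilpotent. If $p$ is an odd prime dividing no $f(n)$, then $N$ is not nilpotent on $E/pE$.*

**Proof:** (i) Choose $\ell$ by (1.3.3) for the word $w_{n+1}$, and expand
$$N^\ell=\sum N_{i_\ell}\cdots N_{i_1}\otimes W(r_{i_1}\cdots r_{i_\ell}).$$
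By (1.3.4), the word in every nonzero term begins a run, and so contains $w_{n+1}$. By (1.3.5), $W(w_{n+1})$ is divisible by $c_n$, hence by $p$. Thus every term is divisible by $p$.

(ii) For finite words $\alpha,\beta$ and $z\in C_0$, let $[\sigma,\alpha,\beta;z]$ denote $x_\alpha y_\beta z$ in the summand $\sigma$ of $C$. Suppose that the letter to be inspected is present, and that $r_i$ sends $(\sigma,\alpha,\beta)$ to $(\sigma',\alpha',\beta')$. Then $N_j$ kills this element for $j\ne i$, and $N_i$ sends it to $[\sigma',\alpha',\beta';z']$. Here $z'=z$ if $i=2$, and $z'=Jz$ otherwise.

The word $w_n$ contains an even number of rules other than $r_2$. So (1.3.2) gives, for every $v\in L$,
$$N^{|w_n|}\big([\uparrow,\bullet^nu,u;z]\otimes Pv\big)=[\downarrow,\bullet^nu,u;z]\otimes W(w_n)Pv.$$
Popping the two words and applying $Q$ turns the right side into $c_n\,z\otimes v$.

The tensors $z\otimes v$ span a nonzero free $\mathbb Z[1/2]$-module. Therefore $N^{|w_n|}\ne0$. If $p$ is odd and divides no value of $f$, then $p\nmid c_n$, and $N^{|w_n|}$ is also nonzero modulo $p$. Since $|w_n|\to\infty$, this proves (ii). ◇

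## (1.4).— THE MODULE $V$ AND THE COMPLEX $X$:

Put $G=\Pi^5\times\langle\tau\rangle\cong\Gamma^5\times\mathbb Z^6$. This is a torsion-free solvable group of matrices over $\mathbb Z[1/2]$. By (1.2.1), it has a finite classifying complex $B$ of dimension $31$.

**Proposition (1.4.1):** *Let $S$ be a recursively enumerable set of primes containing $2$. There is a nonzero $\mathbb ZG$-module $V$, torsion-free as an abelian group and with a finite free resolution of length $16$, such that $pV=V$ if and only if $p\in S$.*

**Proof:** Choose $f$ by (1.2.4), so that the primes dividing its values are exactly those of $S$. Form $E$ and $N$ as above, and let $V$ be the cokernel of
$$1-\tau\otimes N:\ \mathbb Z[\tau^{\pm1}]\otimes E\longrightarrow\mathbb Z[\tau^{\pm1}]\otimes E.$$
This map is injective, as one sees from the term of lowest degree in $\tau$.

Since $M$ is flat over $\mathbb Z$, the tensor product of five copies of the resolution in (1.2.2) resolves $M^{\otimes5}$ over $\mathbb Z[\Pi^5]$. Thus $\mathbb Z[\tau^{\pm1}]\otimes E$ has a finite free resolution of length $15$ over $\mathbb ZG$. The mapping cone of a lift of $1-\tau\otimes N$ is a finite free resolution of $V$ of length $16$.

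In $V$ we have $\tau^i\otimes e=\tau^{i+1}\otimes Ne$. So, as an abelian group, $V$ is the direct limit of copies of $E$ along $N$. In particular it is torsion-free, and (1.3.6)(i) gives $pV=V$ for $p\in S$.

If $V$ were zero, every element of $E$ would be killed by a power of $N$. As $E$ is finitely generated over $\mathbb Z[\Pi^5]$, the operator $N$ would then be nilpotent, contrary to (1.3.6)(ii). The same argument applied to $E/pE$ shows that $V/pV\ne0$ for $p\notin S$. ◇

**Proposition (1.4.2):** *Let $V$ be a $\mathbb ZG$-module with a finite free resolution of length $\ell\ge1$. Let $n\ge\ell+2$, and suppose that $H_i(K(V,n))=0$ for $n<i<2n$. Then one can attach finitely many cells of dimensions $n,\dots,n+\ell$ to $B$ so as to obtain a complex $X$ with*
$$\pi_1X=G,\qquad \widetilde H_n(\widetilde X)\cong V,\qquad \widetilde H_i(\widetilde X)=0\quad(i\ne n).$$

**Proof:** Let $G$ act on a functorial pointed model of $K(V,n)$, and put $Y=\widetilde B\times_GK(V,n)$. The base point gives a map $B\to Y$ that is an isomorphism on $\pi_1$, and $\widetilde Y\simeq K(V,n)$.

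Write the resolution as $0\to F_\ell\to\dots\to F_0\to V\to0$. Put $Z_0=V$ and $Z_{j+1}=\ker(F_j\to Z_j)$, so that $Z_{\ell+1}=0$. We construct finite complexes $X_j$ with maps to $Y$ such that, for $i<2n$,
$$H_i(\widetilde Y,\widetilde X_j)\cong\begin{cases}Z_j&\text{if }i=n+j,\\0&\text{otherwise.}\end{cases}$$
Relative groups are taken using mapping cylinders. We start with $X_0=B$.

Given $X_j$ with $j\le\ell$, the relative Hurewicz theorem identifies $\pi_{n+j}(Y,X_j)$ with $Z_j$. For each basis element of $F_j$, use its image in this group to attach an $(n+j)$-cell to $X_j$ and to extend the map to $Y$. Call the result $X_{j+1}$. Since $n+j+1<2n$, the sequence of the triple gives
$$0\to H_{n+j+1}(\widetilde Y,\widetilde X_{j+1})\to F_j\to Z_j\to H_{n+j}(\widetilde Y,\widetilde X_{j+1})\to0.$$
The other relative groups are unchanged. This completes the induction.

Put $X=X_{\ell+1}$. Then $H_i(\widetilde X)\cong H_i(\widetilde Y)$ for $i\le2n-2$. Also $\widetilde H_i(\widetilde X)=H_i(\widetilde X,\widetilde B)=0$ for $i>n+\ell$. As $n+\ell\le2n-2$, the proposition follows. ◇

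## Conclusion and proof of Theorem (1.0):

Take $\ell=16$ and $n=18$.

(i) Apply (1.4.1) to the set of all primes; the sequence $f(n)=n+1$ suffices here. The module $V$ is nonzero, torsion-free and divisible, so it is a $\mathbb Q$-vector space. By (1.1.3) and (1.4.2), there is a finite complex $X$ with $\pi_1X=G$ whose universal cover has reduced homology $V$, concentrated in degree $18$. Then $\pi_{18}(X)\cong V\ne0$. By the implication (a) ⇒ (b) of (1.1.2), every $\pi_i(X)$ with $i\ge2$ is a $\mathbb Q$-vector space.

(ii) Let $S$ be recursively enumerable, and let $S'$ be its union with the prime divisors of $2\mu_{18}$. By (1.4.1), (1.1.3) and (1.4.2), there is a finite non-aspherical complex of dimension at most $34$, with fundamental group $G$, whose universal cover is $\mathbb F_p$-acyclic exactly for $p\in S'$.

Form its wedge $X$ with the Moore spaces $S^2\cup_pe^3$, for the finitely many $p\in S'\setminus S$. Each of them adds a direct sum of copies of $\mathbb Z/p$ to the homology of the universal cover. So $\widetilde X$ is $\mathbb F_p$-acyclic exactly for $p\in S$, and $S(X)=S$ by (1.1.2).

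Conversely, let $X$ be a finite connected complex whose fundamental group $\pi$ has a finite classifying complex $B\pi$. Let $D$ be the mapping cone of the induced map $C_*(\widetilde X)\to C_*(\widetilde{B\pi})$. It is a bounded complex of finitely generated free $\mathbb Z\pi$-modules. By (1.1.2), $p\in S(X)$ if and only if $D/pD$ is acyclic. This holds if and only if there are matrices $\eta$ over $\mathbb Z\pi$ with
$$\partial\eta+\eta\partial\equiv1\pmod p.$$
Such a congruence follows from finitely many equalities between words in $\pi$. These equalities can be enumerated, because $\pi$ is finitely presented. A search over $p$, over $\eta$ and over these equalities therefore enumerates $S(X)$.

(iii) Apply (1.1.4) to the complexes just constructed. The resulting manifold $X'$ is not aspherical, and its universal cover is $\mathbb F_p$-acyclic for the same primes as $\widetilde X$. Both assertions follow from (1.1.2). ◇

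**Remark (1.4.3):** "Solvable" cannot be replaced by "polycyclic" in (i). If $\pi_1X$ is polycyclic, its group ring is noetherian, so $\widetilde H_*(\widetilde X)$ is a finitely generated module. By [Ha], such a module contains a free abelian subgroup whose quotient is a torsion group involving only finitely many primes. It therefore cannot be a nonzero $\mathbb Q$-vector space.

## BIBLIOGRAPHICAL REFERENCES

**[Ca]** C. Casacuberta: *On Postnikov pieces of finite dimension*, Collect. Math. 49 (1998).

**[CCS]** N. Castellana, J. A. Crespo, J. Scherer: *On the homotopy groups of p-completed classifying spaces*, arXiv:math/0507139.

**[COT]** J. Cassaigne, N. Ollinger, R. Torres-Avilés: *A small minimal aperiodic reversible Turing machine*, J. Comput. System Sci. 84 (2017).

**[Da]** M. W. Davis: *The geometry and topology of Coxeter groups*, Princeton University Press, 2008.

**[DW]** W. G. Dwyer, C. W. Wilkerson: *Spaces of null homotopic maps*, Astérisque 191 (1990).

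**[Gr]** Ł. Grabowski: *On Turing dynamical systems and the Atiyah problem*, Invent. Math. 198 (2014).

**[Ha]** P. Hall: *On the finiteness of certain soluble groups*, Proc. London Math. Soc. (3) 9 (1959).

**[HMR]** P. Hilton, G. Mislin, J. Roitberg: *Localization of nilpotent groups and spaces*, North-Holland, 1975.

**[Ho]** P. K. Hooper: *The undecidability of the Turing machine immortality problem*, J. Symbolic Logic 31 (1966).

**[Kr]** R. Kropholler: *Constructing groups of type $FP_2$ over fields but not over the integers*, preprint, 2021.

**[Le]** W. G. Leavitt: *The module type of a ring*, Trans. Amer. Math. Soc. 103 (1962).

**[LS]** J. Lannes, L. Schwartz: *À propos de conjectures de Serre et Sullivan*, Invent. Math. 83 (1986).

**[MN]** C. A. McGibbon, J. A. Neisendorfer: *On the homotopy groups of a finite dimensional space*, Comment. Math. Helv. 59 (1984).

**[S1]** J.-P. Serre: *Homologie singulière des espaces fibrés*, Ann. of Math. 54 (1951).

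**[S2]** J.-P. Serre: *Cohomologie modulo 2 des complexes d'Eilenberg–MacLane*, Comment. Math. Helv. 27 (1953).

**[Wa]** C. T. C. Wall: *Finiteness conditions for CW-complexes*, Ann. of Math. 81 (1965).
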